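\documentclass[12pt]{amsart}
\usepackage{a4,amsfonts,amssymb}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand\Z{{\mathbb{Z}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\F{{\mathbb{F}}}
\newcommand\A{{\mathbb{A}}}
\newcommand\eE{{\mathcal{E}}}
\newcommand\gG{{\mathcal{G}}}
\newcommand\hH{{\mathcal{H}}}
\newcommand\kK{{\mathcal{K}}}
\newcommand\lL{{\mathcal{L}}}
\newcommand\nN{{\mathcal{N}}}
\newcommand\tT{{\mathcal{T}}}
\newcommand\id{{\mathrm{id}}}
\newcommand\hgt{{\mathrm{ht}}}

\begin{document}
\title{The minimal exact crossed product and the coarse groupoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any locally compact group, we compute the smallest exact crossed product, and the smallest exact and Morita compatible one $\rtimes_\eE$, in terms of the coarse groupoid. We construct a finitely generated group $\Lambda$ such that $K_0(C^*_\eE(\Lambda))\to K_0(C^*_r(\Lambda))$ is not surjective. Thus the two functors differ, and the Baum--Guentner--Willett reformulation changes the Baum--Connes conjecture even for trivial coefficients.
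\end{abstract}
\maketitle

\section*{Introduction}
Let $G$ be a locally compact group and $A$ a $G$-algebra. Between the full and the reduced crossed products there are in general many completions of $C_c(G,A)$. A functorial choice $A\rtimes_\mu G$ of such a completion is called a \emph{crossed product functor}. We write $C^*_\mu(G)=\C\rtimes_\mu G$.

The Baum--Connes conjecture with coefficients predicts that the assembly map $K_*^{top}(G;A)\to K_*(A\rtimes_r G)$ is bijective. The counterexamples of \cite{hls} come from the failure of exactness of $\rtimes_r$. Baum, Guentner and Willett \cite{bgw} therefore replaced $\rtimes_r$ by $\rtimes_\eE$, the smallest functor which is exact and Morita compatible. This raises a basic problem: is the quotient map $C^*_\eE(G)\to C^*_r(G)$ always an isomorphism, at least in $K$-theory? The original conjecture has recently been disproved for trivial coefficients, by means of a projection of irrational trace \cite{oai}. A positive answer would thus disprove the reformulated conjecture too.

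In \cite{bew2}, it was shown that the smallest exact functor has group algebra $C^*_r(G)$. It was also stated there that this functor is Morita compatible, which would give a positive answer, but an erratum points out a gap in the proof. For discrete groups, Kranz and Siebenand \cite{ks} described the smallest exact correspondence functor, which agrees with $\rtimes_\eE$ on separable algebras \cite{bew1}, by means of a tensor product of Kirchberg. They deduced that it has the same group algebra as the largest injective functor of \cite{bew3}. That algebra is the closure of $\C[G]$ in the full uniform Roe algebra. The full and reduced uniform Roe algebras are now known to differ for every non-exact discrete group (\cite{flz}, see also \cite{dt}), but this does not settle the problem for the subalgebras generated by the group.

Extending \cite{sty}, Tu \cite{tu} attached a groupoid $\gG(M)$ to every proper metric space $M$ of bounded geometry, discrete or not. Its unit space is the spectrum of the algebra $UC_b(M)$ of bounded uniformly continuous functions. A net in $M$ gives a transversal, a closed subspace gives a closed subgroupoid, and one passes from the subgroupoid to $\gG(M)$ by induction. The case $M=G$ appears in our formula for $\rtimes_\eE$.

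We obtain two main results. The first is a formula for both minimal functors, valid for all locally compact groups (Theorem~\ref{thm:minimal}). In particular, $A\rtimes_\eE G$ is the closure of $C_c(G,A)$ in $(A\otimes UC_b(G))\rtimes_{\max}G$, a \emph{full} crossed product by Tu's groupoid. For discrete $G$ and $A=\C$, this is the result of \cite{ks} just quoted. By restricting to a net, we deduce that a non-exact second-countable group has no crossed product functor which is both exact and injective (Theorem~\ref{thm:injective}), which answers a question of \cite{bew3}.

The second is a negative solution of the problem (Theorem~\ref{thm:main}). We construct a finitely generated group $\Lambda$ whose canonical trace maps $K_0(C^*_\eE(\Lambda))$ into $\Z[1/2]$, but takes an irrational value on $K_0(C^*_r(\Lambda))$. It follows that the smallest exact functor is not Morita compatible. The existence of projections of irrational trace is due to \cite{oai}; we give a self-contained construction because we need to control the presentation of the group. The new point is that the class of our projection does not lift to $C^*_\eE(\Lambda)$.

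\section{Notations and conventions}
A locally compact group $G$ is endowed with a left Haar measure, and $\Delta$ is its modular function. We denote by $\lambda$ the left regular representation on $\hH=L^2(G,\ell^2)$, and by $\kK$ the algebra of compact operators on $\hH$, with the action $\mathrm{Ad}\,\lambda$.

Our $G$-algebras need not be separable, and representations of $C^*$-algebras may be degenerate. Scalar products are linear in the second variable. We will use Fell's absorption principle: for every covariant pair $(\pi,u)$, the representation $(\pi\otimes 1)\rtimes(u\otimes\lambda)$ is continuous for the reduced norm.

A crossed product functor $\rtimes_\mu$ consists of a $C^*$-norm on $C_c(G,A)$ for each $G$-algebra $A$, such that $\|\cdot\|_r\le\|\cdot\|_\mu\le\|\cdot\|_{\max}$ and equivariant $*$-homomorphisms induce contractions. Such functors are ordered by their norms. A functor is \emph{exact} if it preserves short exact sequences, and \emph{injective} if it preserves injections. It is \emph{Morita compatible} if the isomorphism
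$$(A\otimes\kK)\rtimes_{\max}G\cong(A\rtimes_{\max}G)\otimes\kK,$$
under which $(\pi\otimes\id)\rtimes(u\otimes\lambda)$ corresponds to $(\pi\rtimes u)\otimes\id$, descends to an isomorphism $(A\otimes\kK)\rtimes_\mu G\cong(A\rtimes_\mu G)\otimes\kK$. The group $G$ is exact if $\rtimes_r$ is.

For a discrete group, $\tau$ denotes the canonical trace on any $C^*_\mu(G)$, as well as the induced map on $K_0$.

\section{Crossed products and the coarse groupoid of a group}
In this section, we define the two functors which will turn out to be minimal.

Let $D=UC_b(G)$ be the algebra of bounded continuous functions $\varphi$ on $G$ such that $g\mapsto\varphi(g^{-1}\cdot)$ is norm continuous. It is a $G$-algebra for left translation; let $\beta_uG$ be its spectrum.

If $G$ is second-countable, its topology comes from a proper right-invariant distance. Let $M$ be the resulting metric space. Then $D=UC_b(M)$, and the formula
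\begin{equation}\label{eq:kernel}
f(g)(x)=k(x,g^{-1}x)
\end{equation}
identifies the bounded, uniformly continuous functions $k$ on $M\times M$ which are supported at bounded distance from the diagonal with the elements $f$ of $C_c(G,D)$. Hence the groupoid $\gG(M)$ of \cite{tu} is $\beta_uG\rtimes G$. This explains the following terminology.

\begin{defi}
A \emph{coarse representation} of a $G$-algebra $A$ is a triple $(\pi,\Phi,u)$, where $(\pi,u)$ and $(\Phi,u)$ are covariant representations of $A$ and of $D$ on the same Hilbert space, $\Phi$ is unital, and $\pi(A)$ commutes with $\Phi(D)$. It is \emph{tempered} if $\Phi\rtimes u$ is continuous for the reduced norm.

For $f\in C_c(G,A)$, let $\|f\|_c$ (resp. $\|f\|_t$) be the supremum of $\|(\pi\rtimes u)(f)\|$ over all coarse (resp. tempered coarse) representations.
\end{defi}

Thus $A\rtimes_cG$ is the closure of $C_c(G,A)$ in $(A\otimes D)\rtimes_{\max}G$. Functors of this form were studied in \cite{bgw}, and the assertions on $\rtimes_c$ in the next proposition are known.

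\begin{prop}\label{prop:functors}
Both $\rtimes_c$ and $\rtimes_t$ are exact crossed product functors. Moreover, $\rtimes_c$ is Morita compatible and $C^*_t(G)=C^*_r(G)$.
\end{prop}

\begin{proof}
A regular representation of $A$ becomes a tempered coarse representation if we let $D$ act by multiplication. Hence $\|\cdot\|_r\le\|\cdot\|_t\le\|\cdot\|_c\le\|\cdot\|_{\max}$. Functoriality follows by composing $\pi$ with a morphism.

Let $\mu$ be $c$ or $t$, and let $I$ be an invariant ideal of $A$. If $(\pi,\Phi,u)$ is a coarse representation of $I$, then the canonical extension of $\pi$ to $A$ is covariant and takes its values in $\pi(I)''$. Therefore $I\rtimes_\mu G\to A\rtimes_\mu G$ is isometric.

Let $f\in C_c(G,A)$, with image $\dot f\in C_c(G,A/I)$. We have to show that the distance from $f$ to $I\rtimes_\mu G$ is at most $\|\dot f\|_\mu$. Let $C$ be the completion of $C_c(G,A\otimes D)$ in the coarse (resp. tempered coarse) representations of $A$, and let $J\subset C$ be the closure of $C_c(G,I\otimes D)$. If $(e_j)$ is an approximate unit of $I$, then $e_jf\in C_c(G,I)$, and $e_jy\to y$ for $y\in J$. Thus
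$$\limsup_j\|f-e_jf\|_\mu\le\|f+J\|_{C/J}.$$
A faithful nondegenerate representation of $C/J$ comes from a coarse representation of $A/I$. When $\mu=t$, the latter is tempered, since the map from $C_c(G,D)$ to the multiplier algebra of $C$ is then continuous for the reduced norm. So $\|f+J\|\le\|\dot f\|_\mu$, which proves exactness.

Morita compatibility of $\rtimes_c$ follows from that of $\rtimes_{\max}$, applied to the morphism $A\to A\otimes D$. Finally, in a tempered coarse representation, $u$ extends to $C^*_r(G)\subset D\rtimes_rG$.
\end{proof}

\section{The minimal exact crossed products}
Our aim is to show that a tempered coarse representation becomes continuous for the reduced norm after pull-back to a suitable extension of $A$. Until Proposition~\ref{prop:cover}, we fix such a representation $(\pi,\Phi,u)$ on a Hilbert space $H$.

Let $R=D\rtimes_rG$ and $\sigma=\Phi\rtimes u$. Multiplication operators and $\lambda$ give a representation of $R$ on $\hH$. It is faithful, being induced from the evaluation at $e$, whose translates separate the elements of $D$. We say that a net of contractions $V_i:H\to\hH$ is \emph{admissible} if $V_i^*rV_i\to\sigma(r)$ weakly for all $r\in R$.

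\begin{lem}\label{lem:admissible}
Admissible nets exist. Every admissible net satisfies
\begin{itemize}
\item[(i)] $\|V_i\xi\|\to\|\xi\|$ for all $\xi\in H$;
\item[(ii)] $\|\varphi V_i\xi-V_i\Phi(\varphi)\xi\|\to0$ for all $\varphi\in D$ and $\xi\in H$;
\item[(iii)] $\|\lambda_gV_i\xi-V_iu_g\xi\|\to0$, uniformly on compact subsets of $G\times H$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\xi_1,\ldots,\xi_n\in H$ be orthonormal. The state $(r_{jk})\mapsto\frac1n\sum\langle\xi_j,\sigma(r_{jk})\xi_k\rangle$ of $M_n(R)$ is a weak-$*$ limit of vector states of $\hH^n$, since this representation is faithful and has infinite multiplicity. We get a net of families $(\zeta_1,\ldots,\zeta_n)$ in $\hH$ such that $\langle\zeta_j,r\zeta_k\rangle\to\langle\xi_j,\sigma(r)\xi_k\rangle$ for all $r\in R$. A net of states which converges to a state also converges on multipliers, so $\langle\zeta_j,\zeta_k\rangle\to\delta_{jk}$. Hence the norms of the operators $\xi\mapsto\sum\zeta_j\langle\xi_j,\xi\rangle$ tend to $1$. Normalizing them, and letting the span of the $\xi_j$ increase, we obtain an admissible net.

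For any admissible net,
$$\|rV_i\xi-V_i\sigma(r)\xi\|^2=\|V_i\sigma(r)\xi\|^2-\|\sigma(r)\xi\|^2+o(1).$$
As $\|V_i\|\le1$, both sides tend to $0$. This gives (i) for the vectors $\sigma(r)\xi$, which span a dense subspace. Applying the same convergence to $\varphi r$ and to $\lambda_gr$, we get (ii) and (iii). Uniformity follows from $\|V_i\|\le1$ and from the norm continuity of $g\mapsto\lambda_gr$.
\end{proof}

Let $\nN=L^\infty(G)\bar\otimes\lL(\ell^2)\subset\lL(\hH)$. Given an admissible net, a \emph{lift} of $b\in\lL(H)$ is a bounded net $(T_i)$ in $\nN$ such that $T_iV_i-V_ib$ and $T_i^*V_i-V_ib^*$ tend to $0$ strongly.

\begin{lem}\label{lem:lift}
There is an admissible net for which every element of $\Phi(D)'$ has a lift.
\end{lem}

\begin{proof}
By linearity, it suffices to lift the unitaries $b\in\Phi(D)'$. We use Day's convexity argument. For a contraction $V:H\to\hH$ and $\xi,\eta\in H$, define $\delta_V(b,\xi,\eta)\in L^1(G)$ by
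$$\delta_V(b,\xi,\eta)(x)=\langle(Vb\xi)(x),(Vb\eta)(x)\rangle-\langle(V\xi)(x),(V\eta)(x)\rangle.$$

Let $(V_i)$ be admissible, and let us show that $\delta_i=\delta_{V_i}(b,\xi,\eta)$ tends weakly to $0$. For $\varphi\in D$, Lemma~\ref{lem:admissible} (i) and (ii) give
$$\int\varphi\delta_i\to\langle b\xi,\Phi(\varphi)b\eta\rangle-\langle\xi,\Phi(\varphi)\eta\rangle=0.$$
Let now $\varphi\in L^\infty(G)$ and $\varepsilon>0$. By (iii), the strong continuity of $u$ and the Cauchy--Schwarz inequality, there is a compact neighborhood $U$ of $e$ such that $\limsup_i\sup_{g\in U}\|\delta_i(g\,\cdot)-\delta_i\|_1\le\varepsilon$. Take $k\in C_c(G)_+$ supported in $U$, of integral $1$. Then $k*\varphi\in D$, and $\limsup_i|\int(k*\varphi-\varphi)\delta_i|\le\varepsilon\|\varphi\|_\infty$. Hence $\int\varphi\delta_i\to0$.

Consider a quadruple $(i_0,F,E,\varepsilon)$, where $i_0$ is an index, $F$ is a finite set of unitaries of $\Phi(D)'$, $E\subset H$ is finite and $\varepsilon>0$. By Mazur's theorem, there are $i_1,\ldots,i_m\ge i_0$ and $t_1,\ldots,t_m\ge0$ of sum $1$ such that $V=\bigoplus_kt_k^{1/2}V_{i_k}$ satisfies
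$$\sum_{\xi,\eta\in E}\|\delta_V(b,\xi,\eta)\|_1\le\varepsilon\qquad(b\in F).$$
Here we identify $(\ell^2)^m$ with $\ell^2$, and use $\delta_V=\sum t_k\delta_{V_{i_k}}$. These operators $V$, indexed by the quadruples, form an admissible net.

Fix such a $V$, and $b\in F$. For $x\in G$, let $X(x),Y(x):\C^E\to\ell^2$ be the operators with columns $(V\xi)(x)$ and $(Vb\xi)(x)$, $\xi\in E$. Write the polar decompositions $X=U_X|X|$ and $Y=U_Y|Y|$, and put $T=U_YU_X^*$. This is a measurable field of contractions, since $U_X=\lim_nX(X^*X+1/n)^{-1/2}$. We have $TX-Y=U_Y(|X|-|Y|)$, so the Powers--St\o rmer inequality gives
$$\sum_{\xi\in E}\|TV\xi-Vb\xi\|^2\le\int_G\big\||X|-|Y|\big\|_2^2\le\int_G\|X^*X-Y^*Y\|_1\le\varepsilon.$$
By symmetry, $\sum_{\xi\in E}\|T^*Vb\xi-V\xi\|^2\le\varepsilon$. Taking $T=0$ when $b\notin F$, we obtain a lift of $b$.
\end{proof}

\begin{prop}\label{prop:cover}
There are a $G$-algebra $B$ and an equivariant surjection $q:B\to A$ such that $(\pi\circ q)\rtimes u$ is continuous for the reduced norm of $C_c(G,B)$.
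\end{prop}

\begin{proof}
Take $(V_i)$ as in Lemma~\ref{lem:lift}. The pairs $(a,(T_i))$ such that $(T_i)$ lifts $\pi(a)$ form a $C^*$-subalgebra of $A\oplus\prod_i\nN$. For such a pair and $\xi\in H$, Lemma~\ref{lem:admissible} (iii) implies that
\begin{equation}\label{eq:uniform}
\|\lambda_gT_i\lambda_g^*V_i\xi-V_i\pi(g\cdot a)\xi\|\to0
\end{equation}
uniformly for $g$ in a compact set, because a bounded strongly convergent net converges uniformly on compact sets of vectors. So $G$ acts on this subalgebra. Let $B$ be the set of its elements with norm continuous orbit map, and $q$ the first projection.

For $k\in C_c(G)$, the pair formed by $\int k(g)\,g\cdot a\,dg$ and by the strong integrals $\int k(g)\lambda_gT_i\lambda_g^*\,dg$ belongs to $B$: this follows from (\ref{eq:uniform}), its analogue for adjoints, and the continuity of translation in $L^1(G)$. Hence $q$ has dense range, and is surjective.

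Let $\rho_i:B\to\nN$ be the $i$-th projection. Choose a unit vector $\theta\in\hH$, and define an isometry $J:\hH\to\hH\otimes\hH$ by $(J\zeta)(x)=\zeta(x)\otimes\lambda_x\theta$. It intertwines $(\rho_i,\lambda)$ with $(\rho_i\otimes1,\lambda\otimes\lambda)$. By Fell absorption, $\|(\rho_i\rtimes\lambda)(f)\|\le\|f\|_r$ for $f\in C_c(G,B)$. On the other hand,
$$\rho_i(f(g))\lambda_gV_i\xi-V_i\pi(q(f(g)))u_g\xi\to0$$
uniformly in $g$, since $f$ has compact support and compact range. Integrating, and using Lemma~\ref{lem:admissible} (i), we get $\|((\pi\circ q)\rtimes u)(f)\xi\|\le\|f\|_r\|\xi\|$.
\end{proof}

\begin{theo}\label{thm:minimal}
Let $G$ be a locally compact group. Then $\rtimes_t$ is the smallest exact crossed product functor, and $\rtimes_c$ is the smallest exact and Morita compatible one. In other words, $A\rtimes_\eE G$ is the closure of $C_c(G,A)$ in $(A\otimes UC_b(G))\rtimes_{\max}G$.
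\end{theo}

\begin{proof}
Let $\rtimes_\mu$ be exact, let $(\pi,\Phi,u)$ be a tempered coarse representation of $A$, and take $q:B\to A$ as above. Then $(\pi\circ q)\rtimes u$ is a representation of $B\rtimes_\mu G$ which vanishes on $\ker q\rtimes_\mu G$. By exactness, it factors through $A\rtimes_\mu G$. Thus $\|\cdot\|_t\le\|\cdot\|_\mu$.

Suppose in addition that $\rtimes_\mu$ is Morita compatible, and let $(\pi,\Phi,u)$ be any coarse representation of $A$. By Fell absorption, $(\pi\otimes\id,\Phi\otimes1,u\otimes\lambda)$ is a tempered coarse representation of $A\otimes\kK$. By the first part, $(\pi\rtimes u)\otimes\id$ factors through $(A\rtimes_\mu G)\otimes\kK$. Thus $\|\cdot\|_c\le\|\cdot\|_\mu$. We conclude by Proposition~\ref{prop:functors}.
\end{proof}

As a first application, the reformulated conjecture constrains the subspaces of a group.

\begin{prop}
Let $G$ be a countable discrete group such that the map $K^{top}_*(G;A)\to K_*(A\rtimes_\eE G)$ is bijective for all $A$. Then every subspace of the metric space $G$ satisfies the full coarse Baum--Connes conjecture with coefficients, in the sense of \cite{tu}.
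\end{prop}

\begin{proof}
Let $A$ be a $\beta G\rtimes G$-algebra. Since $D$ acts by central multipliers of $A$, every nondegenerate covariant representation of $A$ is part of a coarse one. Hence $A\rtimes_\eE G=A\rtimes_{\max}G$. By \cite[\S3]{tu}, the assembly maps of $G$ and of $\beta G\rtimes G$ with coefficients in $A$ can be identified. So the space $G$ satisfies the full coarse conjecture with coefficients, and that conjecture passes to closed subspaces \cite[\S4]{tu}.
\end{proof}

\section{Crossed products which are exact and injective}
In this section, $G$ is second-countable and carries a proper right-invariant distance. The first lemma expresses the fact that a net is a transversal for the coarse groupoid \cite{tu}; compare \cite{bcl}.

\begin{lem}\label{lem:net}
If $R=D\rtimes_rG$ is nuclear, then $G$ is exact.
\end{lem}

\begin{proof}
We represent $R$ faithfully on $L^2(G)$. Let $X\subset G$ be a maximal $1$-separated subset; it is uniformly locally finite. Choose $\theta\in C_c(G)$ of $L^2$-norm $1$, supported in the open ball of center $e$ and radius $1/2$. Define an isometry $V:\ell^2(X)\to L^2(G)$ by $(V\delta_x)(y)=\Delta(x)^{-1/2}\theta(yx^{-1})$.

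Elements of $C_c(G,D)$ have finite propagation, so $V^*RV$ is contained in the uniform Roe algebra $C^*_u(X)$. Conversely, let $T=(T_{xx'})$ be a bounded operator of finite propagation on $\ell^2(X)$. Put $\theta'=\Delta^{1/2}\theta$ and
$$k(y,y')=\sum_{x,x'}T_{xx'}\,\theta'(yx^{-1})\,\overline{\theta'(y'x'^{-1})}.$$
This function is bounded, uniformly continuous and supported at bounded distance from the diagonal. If $f\in C_c(G,D)$ is given by (\ref{eq:kernel}), the change of variable $y'=g^{-1}y$ shows that $VTV^*$ is the image of $\Delta^{-1/2}f$. Therefore $C^*_u(X)$ is isomorphic to a corner of $R$, and is nuclear.

It follows that $X$ has property A \cite{sty}. Then $G$ is amenable at infinity \cite{dl}, hence exact \cite{ad}.
\end{proof}

\begin{theo}\label{thm:injective}
A second-countable locally compact group admits a crossed product functor which is both exact and injective if and only if it is exact.
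\end{theo}

\begin{proof}
If $G$ is exact, then $\rtimes_r$ has both properties. Conversely, let $\rtimes_\mu$ be exact and injective. Let $\sigma=\Phi\rtimes u$ be the universal representation of $R$, on a space $H$. We let $G$ act trivially on $Q=\sigma(R)'$ and on $\lL(H)$. The formula $\pi(b\otimes\varphi)=b\Phi(\varphi)$ defines a tempered coarse representation $(\pi,\Phi,u)$ of $Q\otimes D$. For $f=\sum b_j\otimes f_j$ with $b_j\in Q$ and $f_j\in C_c(G,D)$, Theorem~\ref{thm:minimal} and injectivity give
$$\Big\|\sum b_j\sigma(f_j)\Big\|\le\|f\|_{(Q\otimes D)\rtimes_\mu G}=\|f\|_{(\lL(H)\otimes D)\rtimes_\mu G}.$$
The last term is at most the norm of $f$ in $\lL(H)\otimes_{\max}(D\rtimes_{\max}G)$. By Lance's extension argument \cite[Proposition~3.6.5]{bo}, the identity of $Q$ extends to a completely positive contraction $\lL(H)\to\sigma(R)'=Q$. So $Q$ is injective, and so is its commutant $R^{**}$. Hence $R$ is nuclear \cite[Chapter~9]{bo}, and Lemma~\ref{lem:net} applies.
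\end{proof}

\section{Relators in a graphical small cancellation group}\label{sec:relators}
We now prepare the construction of $\Lambda$. We start by recalling the facts that we need.

For each large prime $q\equiv1\pmod{116}$, Lubotzky, Phillips and Sarnak \cite{lps} construct a connected $30$-regular graph with $q(q^2-1)/2$ vertices, girth at least $2\log_{29}q$ and diameter $O(\log q)$. Apart from the simple eigenvalue $30$, its adjacency spectrum lies in $[-2\sqrt{29},2\sqrt{29}]$. Choose a sequence $(\Theta_n)$ of these graphs, with $q$ increasing. Let $N_n$ be the number of vertices, $g_n$ the girth, and $\ell_n=g_n/12$. We may assume that $1<\lfloor\ell_n\rfloor<\lfloor\ell_{n+1}\rfloor$.

By a theorem of Osajda \cite[Theorem~2.7]{os}, the edges can be oriented and labelled by a finite set $S$, so that reduced paths carry reduced words in $S^\pm=S\sqcup S^{-1}$, and
\begin{itemize}
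\item[(P)] the label of a reduced path of length $\ge\ell_n$ in $\Theta_n$ is carried by no other path in $\coprod_m\Theta_m$.
\end{itemize}
Adding unused letters, we may assume that the proportion of subsets of $S^\pm$ which have exactly $30$ elements is at most $2^{-12}$. All these properties persist if some of the graphs are discarded.

Let $\Gamma$ (resp. $\Gamma_k$) be the group generated by $S$ whose relations are the labels of the closed paths of all the $\Theta_n$ (resp. of $\Theta_1,\ldots,\Theta_k$). These are graphical $C'(1/12)$ presentations. Therefore the groups are torsion free, and $\Gamma_k$ is hyperbolic \cite{gr}. Moreover, every label-preserving map from one of the defining graphs $\Theta_n$ to the Cayley graph is an isometric embedding with convex image \cite[Lemma~2.15]{gs}.

We call such an image $Y$ a \emph{relator} of type $n$, and put $\ell_Y=\ell_n$. By (P), a relator determines its type and its identification with $\Theta_n$, and a reduced path common to distinct relators $Y,Y'$ has length $<\min(\ell_Y,\ell_{Y'})$. Each vertex lies in exactly $N_n$ relators of type $n$.

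Until Proposition~\ref{prop:structure}, we work in the Cayley graph of $\Gamma$ or of any $\Gamma_k$. Its edges join $v$ to $vs$, its distance is $d$, and $|v|=d(e,v)$. The first statement is a form of Greendlinger's lemma.

\begin{lem}\label{lem:greendlinger}
Let $\omega$ be a simple closed path, read from a base point $o$. Then $\omega$ has a subpath $\alpha$ which lies on a simple closed path $c$ of some relator, with $|\alpha|>\frac34|c|$. Any geodesic subpath of $\alpha$ has length at most $|c|/2$.
\end{lem}

\begin{proof}
By \cite[Lemma~2.4]{gs}, $\omega$ bounds a diagram whose faces are labelled by simple closed paths of the $\Theta_n$, and in which each interior arc of a face has length less than $1/12$ of its perimeter. As $\omega$ is simple, the diagram is a disc. If it has only one face, take $\alpha=\omega$.

Otherwise, let $e(\Pi)$ and $i(\Pi)$ be the numbers of exterior and interior arcs of a face $\Pi$. The curvature formula \cite[Lemma~2.14]{gs} gives $\sum_\Pi(6-2e(\Pi)-i(\Pi))\ge6$. A term can be positive only if $e(\Pi)=1$ and $i(\Pi)\le3$, and it is then at most $3$. So there are two such faces, and the exterior arc $\alpha$ of one of them does not have $o$ in its interior. The last assertion follows by going around $c$ the other way.
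\end{proof}

In particular, the Cayley graph has no loops or multiple edges. Fix a spanning tree $\tT$ in which the path from each vertex to $e$ is a geodesic of the Cayley graph. Let $Y$ be a relator and $v\in Y$. By convexity, the path in $\tT$ from $v$ to $e$ meets $Y$ in an initial segment. Let $r_Y(v)$ be the last vertex of that segment. The vertices $r_Y(v)$ are called the \emph{roots} of $Y$.

\begin{lem}\label{lem:roots}
Two roots of $Y$ are at distance $<\ell_Y$.
\end{lem}

\begin{proof}
Let $o_1\ne o_2$ be roots, and $\kappa\subset Y$ a geodesic from $o_1$ to $o_2$. Let $\gamma_i$ be the path in $\tT$ from their last common ancestor to $o_i$. It meets $Y$ only at $o_i$, so $\gamma_1\kappa\gamma_2^{-1}$ is a simple closed path. Lemma~\ref{lem:greendlinger} provides $\alpha\subset c\subset Y'$.

If $Y'=Y$ then $\alpha\subset\kappa$ is a geodesic, which is impossible. Hence the part of $\alpha$ in $\kappa$ has length $<\ell_{Y'}\le|c|/12$. The parts of $\alpha$ in $\gamma_1$ and $\gamma_2$ have length at most $|c|/2$, so both have positive length. Therefore $\kappa\subset\alpha\subset Y'$, and $|\kappa|<\ell_Y$.
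\end{proof}

Let $\hgt(Y)$ be the maximum of $|o|$ over the roots $o$ of $Y$, and put
$$P_Y=\{v\in Y\vert\; d(v,r_Y(v))\ge2\ell_Y\}.$$
Let $E_Y$ be the set of edges of $Y$ which are not in $\tT$ and have both ends in $P_Y$.

\begin{prop}\label{prop:structure}
Let $Y$ be a relator.
\begin{itemize}
\item[(i)] $Y-P_Y$ is contained in a ball of $Y$ of radius $3\ell_Y$.
\item[(ii)] If $Y'\ne Y$ and $Y$ meets $P_{Y'}$, then $\hgt(Y')<\hgt(Y)$. In particular, the sets $P_Y$ are pairwise disjoint.
\item[(iii)] The sets $E_Y$ form a partition of the set of edges outside $\tT$.
\item[(iv)] Removing the edges $E_Y$ from $Y$ leaves a spanning tree $\tT_Y$ of $Y$.
\end{itemize}
\end{prop}

\begin{proof}
(i) By Lemma~\ref{lem:roots}, any root can be taken as the center.

(ii) Let $v\in Y\cap P_{Y'}$, $a=d(v,r_Y(v))$ and $b=d(v,r_{Y'}(v))$. The two relators share a reduced path of length $\min(a,b)$. Since $b\ge2\ell_{Y'}$, we get $a<\ell_{Y'}$. By Lemma~\ref{lem:roots},
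$$\hgt(Y')<|v|-b+\ell_{Y'}\le|v|-\ell_{Y'}<|v|-a\le\hgt(Y).$$

(iii) Let $\epsilon$ be an edge outside $\tT$, from $v$ to $v'$. Let $\gamma,\gamma'$ be the paths in $\tT$ from their last common ancestor to $v,v'$. Lemma~\ref{lem:greendlinger}, applied to $\gamma\epsilon\gamma'^{-1}$, provides $\alpha\subset c\subset Y'$. The parts of $\alpha$ in $\gamma$ and in $\gamma'$ have length at most $|c|/2$, so each has length greater than $|c|/4-1\ge2\ell_{Y'}$. Hence $\epsilon\in E_{Y'}$. Uniqueness follows from (ii).

(iv) Each vertex of $Y$ is joined to a root by edges of $\tT\cap Y$. By Lemma~\ref{lem:roots}, a geodesic between two roots avoids $P_Y$. So $\tT_Y$ is connected. Suppose that it contains a simple cycle. Since a ball of radius $3\ell_Y$ in $Y$ spans a tree, the cycle meets $P_Y$. Let $v$ be a vertex of the cycle in $P_Y$, with $|v|$ maximal. By (ii) and (iii), both edges of the cycle at $v$ belong to $\tT$. One of them leads to a child of $v$ in $Y$, which again lies in $P_Y$. This contradicts maximality.
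\end{proof}

We deduce a result of Cohen--Lyndon type (compare \cite{cl}).

\begin{prop}\label{prop:free}
For $k\le j$, the kernel of $\Gamma_k\to\Gamma_j$ is a free group.
\end{prop}

\begin{proof}
Let $\Omega$ be the fundamental group at $e$ of the Cayley graph of $\Gamma_j$. The kernel is the quotient of $\Omega$ obtained by killing the loops in the relators of type $\le k$. The tree $\tT$ gives a basis $(x_\epsilon)$ of $\Omega$, indexed by the edges outside $\tT$.

Choose a base point in each relator $Y$, and join it to $e$ in $\tT$. The tree $\tT_Y$ then gives a basis of $\pi_1(Y)$, with image $(y_\epsilon)_{\epsilon\in E_Y}$ in $\Omega$. By Proposition~\ref{prop:structure}, $y_\epsilon=a_\epsilon x_\epsilon b_\epsilon$, where $a_\epsilon$ and $b_\epsilon$ are words in the $x_{\epsilon'}$ with $\epsilon'\in E_{Y'}$ and $\hgt(Y')<\hgt(Y)$. By induction on $m$, the $y_\epsilon$ of height $\le m$ form a basis of the group generated by the $x_\epsilon$ of height $\le m$. So $(y_\epsilon)$ is a basis of $\Omega$, and the quotient is obtained by killing part of it.
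\end{proof}

\section{The reformulated conjecture with trivial coefficients}
The group $\Lambda$ will be the semi-direct product by $\Gamma$ of the dual of a compact group of configurations. Producing irrational traces from linear conditions on configurations is an idea of Austin \cite{au}. The projection that we use is a version of the one in \cite{hls}.

Let $\A=\F_2^{S^\pm}$, whose elements are viewed as subsets of $S^\pm$. An element is \emph{active} if it has cardinality $30$. Let $c_n\in\A^{\Theta_n}$ be the function which sends a vertex to the set of labels of the oriented edges leaving it. All its coordinates are active.

\begin{lem}\label{lem:codes}
For $n$ large, there is a subspace $C_n\subset\A^{\Theta_n}$ of dimension $N_n+1$ such that
\begin{itemize}
\item[(i)] $c_n\in C_n$, and every other element of $C_n$ has fewer than $N_n/4$ active coordinates;
\item[(ii)] for every ball $B\subset\Theta_n$ of radius $3\ell_n$, the restriction $C_n\to\A^B$ is surjective.
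\end{itemize}
\end{lem}

\begin{proof}
Write $N=N_n$. Let $C_n$ be spanned by $c_n$ and by $N$ independent, uniformly distributed vectors. If $w$ is a nonempty sum of these $N$ vectors, then $w$ and $w+c_n$ are uniformly distributed. Each has at least $N/4$ active coordinates with probability at most $2^N2^{-12N/4}=2^{-2N}$. So, with probability at least $1-2^{1-N}$, this happens for none of them. In that case (i) holds, and no $w$ is equal to $0$ or $c_n$, which gives the dimension.

Condition (ii) fails for a given $B$ with probability at most $2^{\#S^\pm\#B-N}$. There are $N$ balls, $\#B\le30^{g_n/4+1}$ and $N\ge29^{g_n/2-1}$. Hence $\#B=o(N)$, and (ii) holds with probability tending to $1$.
\end{proof}

Discarding finitely many graphs, we assume that $C_n$ is defined for all $n$, and we form the groups $\Gamma$ and $\Gamma_k$ of Section~\ref{sec:relators}. Let
$$Z=\{z\in\A^\Gamma\vert\; z_{|Y}\in C_n\mbox{ for all $n$ and all relators $Y$ of type $n$}\}.$$
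This is a compact abelian group, on which $\Gamma$ acts by left translation. Its dual $\hat Z$ is a quotient of $\bigoplus_\Gamma\hat\A$. Hence
$$\Lambda=\hat Z\rtimes\Gamma$$
is finitely generated, and $C^*_r(\Lambda)=C(Z)\rtimes_r\Gamma$.

\begin{lem}\label{lem:extension}
For every relator $Y_0$ of type $n$, the restriction $Z\to C_n$, $z\mapsto z_{|Y_0}$, is surjective.
\end{lem}

\begin{proof}
After a translation, we may assume that $e\in Y_0$. Then $\hgt(Y_0)=0$, so $Y_0$ meets no $P_Y$ with $Y\ne Y_0$. Prescribe $z$ on $Y_0$, and put $z=0$ on the other vertices which lie in no $P_Y$. We define $z$ on the disjoint sets $P_Y$, $Y\ne Y_0$, by induction on $\hgt(Y)$. By Proposition~\ref{prop:structure} (ii), $z$ is already defined on $Y-P_Y$. By Proposition~\ref{prop:structure} (i) and Lemma~\ref{lem:codes} (ii), it can be extended to $P_Y$ so that the condition on $z_{|Y}$ holds.
\end{proof}

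Let $z\in Z$. We say that the edge from $v$ to $vs$ ($s\in S^\pm$) is \emph{open} if $z(v)$ and $z(vs)$ are active, $s\in z(v)$ and $s^{-1}\in z(vs)$. The open edges form a graph of degree at most $30$. A relator $Y$ of type $n$ is \emph{selected} if $z_{|Y}=c_n$; it is then a connected component of this graph.

Let $f_s$ be the characteristic function of the set of $z$ for which the edge from $e$ to $s$ is open. It is locally constant, so it belongs to $\C[\hat Z]$. Put
$$h=\sum_{s\in S^\pm}f_s\,s\in\C[\Lambda].$$
This element is selfadjoint.

\begin{prop}\label{prop:gap}
The spectrum of $h$ in $C^*_r(\Lambda)$ is contained in $[-\frac{59}2,\frac{59}2]\cup\{30\}$. The spectral projection $p$ associated to $\{30\}$ has trace $\sum_n2^{-N_n-1}$, which is irrational.
\end{prop}

\begin{proof}
For $z\in Z$, let $\pi_z$ be the representation of $C(Z)\rtimes_r\Gamma$ on $\ell^2(\Gamma)$ given by $(\pi_z(fg)\xi)(v)=f(v^{-1}z)\xi(vg)$. The sum of the $\pi_z$ is faithful, and $\pi_z(h)$ is the adjacency operator of the graph of open edges. On a selected relator, its spectrum is in $[-2\sqrt{29},2\sqrt{29}]\cup\{30\}$.

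Consider the open edges which are in no selected relator. Those in $\tT$ form a forest of degree at most $30$, whose adjacency operator has norm at most $2\sqrt{29}$. Each of the others lies in $E_Y$ for some relator $Y$ which is not selected, and joins two active vertices of $P_Y$. Such a $Y$ has fewer than a quarter of its vertices active. If $A_Y$ is its adjacency operator and $\eta\ge0$ is supported on the active vertices, then
$$\langle\eta,A_Y\eta\rangle\le\frac{30}{\#Y}\Big(\sum_v\eta(v)\Big)^2+2\sqrt{29}\,\|\eta\|^2\le\Big(\frac{30}4+2\sqrt{29}\Big)\|\eta\|^2.$$
As the sets $P_Y$ are disjoint, the norm of $\pi_z(h)$ on the complement of the selected relators is at most $\frac{30}4+4\sqrt{29}<\frac{59}2$. This proves the first assertion.

Moreover, $\pi_z(p)$ is the sum of the projections onto the constant functions on the selected relators. By Lemma~\ref{lem:extension}, a given relator of type $n$ is selected with probability $2^{-N_n-1}$ for the Haar measure of $Z$. There are $N_n$ relators of type $n$ through $e$, so
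$$\tau(p)=\int_Z\langle\delta_e,\pi_z(p)\delta_e\rangle\,dz=\sum_nN_n\cdot\frac1{N_n}\cdot2^{-N_n-1}.$$
Since $N_{n+1}-N_n\to\infty$, this binary expansion is not eventually periodic.
\end{proof}

We can already see that $C^*_\eE(\Lambda)\ne C^*_r(\Lambda)$. Since the girths tend to infinity, the parity of the distance defines a character of the coarse groupoid of $\coprod\Theta_n$ at infinity. The next proof induces this character to the coarse groupoid of the ambient group.

\begin{prop}\label{prop:sign}
If $\Lambda'$ is a discrete group containing $\Lambda$, then $C^*_\eE(\Lambda')\to C^*_r(\Lambda')$ is not injective.
\end{prop}

\begin{proof}
Using inversion, identify $C_c(\Lambda',\ell^\infty(\Lambda'))$ with the algebra of bounded kernels $T$ on $\Lambda'\times\Lambda'$ such that $\{x^{-1}y\vert\;T(x,y)\ne0\}$ is finite. The group then acts on $\ell^2(\Lambda')$ by right translations.

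Choose a relator $Y_n$ of type $n$, and $z_n\in Z$ which selects it. Let $F_n\subset\hat Z$ be a finite subgroup containing $vbv^{-1}$ for all $v\in Y_n$ and all $b\in\hat Z$ occurring in some $f_s$. Let $\xi_n\in\ell^2(\Lambda')$ be the unit vector supported on $F_nY_n$ which is given by $\xi_n(av)=(N_n\#F_n)^{-1/2}a(z_n)$. It is real valued. Writing $\bar x\in\Gamma$ for the image of $x\in\Lambda$, put
$$\phi_n(T)=\sum_{x,y\in F_nY_n}(-1)^{d(\bar x,\bar y)}\xi_n(x)T(x,y)\xi_n(y).$$
For each $T$ this sequence is bounded. Let $\phi$ be the limit along a free ultrafilter. Clearly $\phi(1)=1$. We have
$$\phi_n(T^*T)=\sum_{w\in\Lambda'}\sum_{x,y}(-1)^{d(\bar x,\bar y)}\,\overline{T(w,x)\xi_n(x)}\,T(w,y)\xi_n(y).$$
For fixed $w$, the points $\bar x$ which contribute form a subset of $Y_n$ of diameter at most $r$, where $r$ depends only on $T$. If $g_n>3r$, a geodesic triangle with vertices in that subset has even perimeter. So $(-1)^{d(\bar x,\bar y)}=(-1)^{d(\bar x,v_0)}(-1)^{d(v_0,\bar y)}$ for any $v_0$ in the subset, and the inner sum is nonnegative. Thus $\phi$ is positive. Since the algebra is spanned by unitaries, the GNS construction gives a coarse representation of $\C$. By Theorem~\ref{thm:minimal}, $\phi$ defines a state of $C^*_\eE(\Lambda')$.

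For $a\in F_n$ and $v\in Y_n$, the identity $avbs=a(vbv^{-1})vs$ gives
$$(h\xi_n)(av)=\sum_sf_s(v^{-1}z_n)1_{Y_n}(vs)\,\xi_n(av)=30\,\xi_n(av).$$
The kernel of $h$ is nonzero at $(x,y)\in\Lambda\times\Lambda$ only if $d(\bar x,\bar y)=1$. Hence $\phi(h)=-30$, whereas $h\ge-\frac{59}2$ in $C^*_r(\Lambda)\subset C^*_r(\Lambda')$.
\end{proof}

To pass to $K$-theory we compare traces on coverings, as in \cite{hls,wy}. We need two known results on countable groups.
\begin{itemize}
\item[(a)] A group with an amenable normal subgroup and torsion free hyperbolic quotient satisfies the Baum--Connes conjecture. This combines the conjecture with coefficients for hyperbolic groups \cite{la} and for amenable groups \cite{hk} with the extension theorem of \cite{oo}.
\item[(b)] On the image of the assembly map, $\tau$ takes its values in the ring obtained from $\Z$ by inverting the orders of the finite subgroups \cite{lu}.
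\end{itemize}
We also need a variant of Atiyah's $L^2$-index theorem, which we prove by the method of Chatterji and Mislin \cite{cm}.

\begin{lem}\label{lem:atiyah}
Let $q:G_1\to G_2$ be a surjection of countable groups with amenable kernel. Suppose that $G_1$ satisfies the Baum--Connes conjecture, and that some homomorphism $\kappa$ from $G_1$ to a torsion free group $T$ is injective on $\ker q$. Then $q_*:K_0(C^*_r(G_1))\to K_0(C^*_r(G_2))$ preserves $\tau$.
\end{lem}

\begin{proof}
For a countable group $G$, let $t:K_0^{top}(G)\to\R$ be the composition of the assembly map with $\tau$. The full assembly map is natural for all group homomorphisms \cite{mv}. Hence $t$ is preserved by injective homomorphisms, and it suffices to show that $t(q_*x)=t(x)$ for $x\in K_0^{top}(G_1)$.

We may assume that $T$ is countable and acyclic. Indeed, the embedding of a group in an acyclic one given in \cite{bdh} uses only direct products, HNN extensions and an increasing union, so it creates no torsion. Then
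$$K_*^{top}(G_2\times T)=K_*^{G_2}(\underline EG_2\times BT)\cong K_*^{G_2}(\underline EG_2),$$
since $X\mapsto K_*^{G_2}(\underline EG_2\times X)$ is an additive homology theory and $BT$ is acyclic. So the projection $G_2\times T\to G_2$ induces an isomorphism on $K_0^{top}$. If $\iota:G_2\to G_2\times T$ is the inclusion, it follows that $(q,\kappa)_*x=\iota_*q_*x$. Both $(q,\kappa)$ and $\iota$ are injective, whence the result.
\end{proof}

\begin{prop}\label{prop:rational}
We have $\tau(K_0(C^*_\eE(\Lambda)))\subset\Z[1/2]$.
\end{prop}

\begin{proof}
Let $\Lambda_k=\hat Z\rtimes\Gamma_k$, where $\Gamma_k$ acts through $\Gamma$. Let $B_k$ be the closure of $\C[\Lambda_k]$ in $\ell^\infty(\Lambda)\rtimes_{\max}\Lambda_k$. Since $\Lambda$ is the inductive limit of the $\Lambda_k$, the universal property shows that $\ell^\infty(\Lambda)\rtimes_{\max}\Lambda$ is the inductive limit of these crossed products. By Theorem~\ref{thm:minimal},
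$$C^*_\eE(\Lambda)=\varinjlim B_k.$$
Thus any $x\in K_0(C^*_\eE(\Lambda))$ comes from some $y\in K_0(B_k)$. We fix $k$ and $y$.

Let $L_\infty$ be the kernel of $\Gamma_k\to\Gamma$, and let $L\subset L_\infty$ be normal in $\Gamma_k$. Then $L$ is normal in $\Lambda_k$, and $\ell^\infty(\Lambda)$ acts covariantly on $\ell^2(\Lambda_k/L)$ by multiplication. We get a morphism $B_k\to C^*_r(\Lambda_k/L)$. Let $\tau_L$ be the pull-back of the canonical trace. Its restriction to $\Lambda_k$ is the characteristic function of $L$. Consequently, $\tau_L(y)$ is continuous with respect to increasing unions and decreasing intersections of the subgroups $L$.

For $j\ge k$, let $L_j$ be the kernel of $\Gamma_k\to\Gamma_j$. Then
\begin{equation}\label{eq:limit}
\tau(x)=\tau_{L_\infty}(y)=\lim_j\tau_{L_j}(y).
\end{equation}
Fix $j$, and let $L_j^{(m)}$ be the derived series of $L_j$. These subgroups are normal in $\Gamma_k$. By Proposition~\ref{prop:free}, $L_j$ is free, so their intersection is trivial and $L_j/L_j^{(m)}$ is solvable and torsion free. Consider
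$$q:\Lambda_k/L_j^{(m)}\to\Lambda_k/L_j.$$
The source is an extension of $\Gamma_j$ by the amenable group $\hat Z\times(L_j/L_j^{(m)})$, so it satisfies the Baum--Connes conjecture by (a). Its quotient $\Gamma_k/L_j^{(m)}$ is torsion free, and $\ker q=L_j/L_j^{(m)}$ injects into it. Lemma~\ref{lem:atiyah} gives $\tau_{L_j}(y)=\tau_{L_j^{(m)}}(y)$. Letting $m\to\infty$, we obtain $\tau_{L_j}(y)=\tau_{\{e\}}(y)$.

So the sequence in (\ref{eq:limit}) is constant, and $\tau(x)$ is the trace of an element of $K_0(C^*_r(\Lambda_k))$. The group $\Lambda_k$ satisfies the Baum--Connes conjecture by (a), and its finite subgroups lie in the $2$-group $\hat Z$. We conclude by (b).
\end{proof}

\begin{theo}\label{thm:main}
The finitely generated group $\Lambda$ has the following properties.
\begin{itemize}
\item[(i)] The map $K_0(C^*_\eE(\Lambda))\to K_0(C^*_r(\Lambda))$ is not surjective, even rationally. The same holds with any exact and Morita compatible functor in place of $\rtimes_\eE$.
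\item[(ii)] For every discrete group $\Lambda'$ containing $\Lambda$, the map $C^*_\eE(\Lambda')\to C^*_r(\Lambda')$ is not injective, and the smallest exact crossed product functor of $\Lambda'$ is not Morita compatible.
\item[(iii)] One can choose $\Lambda$ so that it embeds in a finitely presented group.
\end{itemize}
\end{theo}

\begin{proof}
By Propositions~\ref{prop:gap} and~\ref{prop:rational}, no nonzero multiple of $[p]$ comes from $K_0(C^*_\eE(\Lambda))$. If $\rtimes_\mu$ is exact and Morita compatible, then $C^*_\mu(\Lambda)\to C^*_r(\Lambda)$ factors through $C^*_\eE(\Lambda)$. This proves (i).

The first part of (ii) is Proposition~\ref{prop:sign}. If $\rtimes_t$ were Morita compatible, it would be equal to $\rtimes_\eE$, which is impossible since $C^*_t(\Lambda')=C^*_r(\Lambda')$.

For (iii), the labelled graphs can be chosen recursively \cite[Remark~2.8]{os}, and the $C_n$ can be found by exhaustive search. The group $\Lambda$ is the quotient of $\hat\A\wr\Gamma$ by the normal closure of the annihilators of the $C_n$, so it is then recursively presented. Higman's embedding theorem applies.
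\end{proof}

\section{Final remarks}
By Proposition~\ref{prop:gap} and (b), the original conjecture fails for $\Lambda$ with trivial coefficients. Proposition~\ref{prop:rational} shows that the reformulation removes this obstruction. We have not proved that $\Lambda$ satisfies the reformulated conjecture. For trivial coefficients, the natural next step would be to decide whether the maps $B_k\to C^*_r(\Lambda_k)$ are isomorphisms in $K$-theory; our argument only controls traces.

In view of \cite{tu}, one may also ask whether the reformulated conjecture passes from a locally compact group $G$ to every closed subgroup $H$. By Theorem~\ref{thm:minimal}, inducing coefficients from $H$ to $G$ leads to the crossed product functor for $H$ defined by tensoring with $UC_b(G)$, and not with $UC_b(H)$. When $H$ is open the two agree, because there are unital $H$-equivariant morphisms between these algebras in both directions. We do not know whether they agree in general.

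\end{document}
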